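# The cohomological GV/PT correspondence for all local del Pezzo surfaces, and the Hausel–Rodriguez-Villegas conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhao proved the cohomological Gopakumar–Vafa/Pandharipande–Thomas (GV/PT) correspondence for local $\mathbb P^2$ and local $\mathbb P^1\times\mathbb P^1$. We prove it for every smooth projective surface, over all divisors whose components have negative canonical degree, as an isomorphism of complexes of mixed Hodge modules. This covers every curve class on every del Pezzo surface. From the case of ruled surfaces we deduce the Hausel–Rodriguez-Villegas formula for the mixed Hodge polynomials of twisted character varieties.

## 1. Results

### 1.1 The correspondence

Let $S$ be a smooth projective complex surface with canonical bundle $K$, and let $X=\operatorname{Tot}(K)$. Call an effective divisor *negative* if $K\cdot C<0$ for each of its irreducible components $C$.

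Let $B_\beta$ be the variety of negative divisors of class $\beta$. It is open in $\operatorname{Div}_\beta(S)$: its complement is the union of the images of $\operatorname{Div}_\alpha\times\operatorname{Div}_{\beta-\alpha}$ with $\alpha\ne0$ and $K\cdot\alpha\ge0$. The union $B=\bigsqcup B_\beta$ is a monoid with finite addition maps. On a del Pezzo surface, $B_\beta$ is the complete linear system.

Let $P=P_{\chi,\beta}$ be the space of compactly supported stable pairs on $X$ of Euler characteristic $\chi$ whose cycle, pushed forward to $S$, lies in $B_\beta$. Let $\pi:P\to B_\beta$ be the Hilbert–Chow map. As in [Zh, §2.3], let $\phi$ be the vanishing cycle module given by Toda's shifted cotangent description with its canonical orientation (see §2). Put
$$\mathcal K_{\chi,\beta}=\pi_*\phi,\qquad \mathbb L^{1/2}=\mathbb Q(-\tfrac12)[-1].$$

Let $U_\beta\subset B_\beta$ be the locus of smooth connected curves. These have genus $g_\beta=1+(\beta^2+K\cdot\beta)/2$, and $U_\beta$ is smooth of dimension $\beta^2+1-g_\beta$. Let $V_\beta$ be the variation of Hodge structure on $U_\beta$ given by $H^1$ of the curves. Let $\mathcal I_{\beta,j}$ be the intersection complex of $\wedge^jV_\beta$ on the closure of $U_\beta$, shifted so that it restricts to $\wedge^jV_\beta[-j]$. It is zero if $U_\beta$ is empty. Put
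$$\mathcal A_\beta=\bigoplus_{j,a,b\ge0}\mathcal I_{\beta,j}\otimes\mathbb L^{\,b-\beta^2/2}\;t^{\,1-g_\beta+j+a+b}.$$
Its underlying constructible complex is the series of [Zh, Definition 1.2].

**Theorem A.** *Let $S$ be any smooth projective surface.*

1. *Each $\mathcal K_{\chi,\beta}$ is pure. With symmetric powers taken along addition of divisors, there is a coefficientwise isomorphism of complexes of mixed Hodge modules on $B$,*
$$\bigoplus_{\beta,\chi}\mathcal K_{\chi,\beta}\otimes\mathbb L^{\chi/2}\,t^\chi\;\cong\;\operatorname{Sym}\Big(\bigoplus_{\beta\neq0}\mathcal A_\beta\Big).$$
2. *Fix any polarization, any $\beta\neq0$ and any $\chi$. Let $h:M_{\beta,\chi}\to B_\beta$ be the moduli space of semistable one-dimensional sheaves with negative support. Let $\mathrm{IC}$ be the intermediate extension of $\mathbb Q\otimes\mathbb L^{-(\beta^2+1)/2}$ from its stable locus. Then*
$$h_*\mathrm{IC}\cong\bigoplus_j\mathcal I_{\beta,j}\otimes\mathbb L^{-(\beta^2+1)/2}.$$

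For $\chi=1$, part 2 says that $\mathcal A_\beta$ is built from the GV data of Maulik–Toda [MT]. Taking stalks or hypercohomology as in [Zh, §§1.2, 9] gives the local and global numerical correspondences, and the refined product formula of Choi–Katz–Klemm [CKK], for every del Pezzo surface.

### 1.2 Higgs bundles and character varieties

Let $C$ be a smooth projective curve of genus $g\ge1$. Let $L$ be either $K_C$ or a line bundle of degree greater than $2g-2$, and put $k=\deg L-(2g-2)$. Let $M_r$ be the moduli space of stable pairs $(E,\theta:E\to E\otimes L)$ of rank $r$ and fixed degree coprime to $r$. Let $P_0\subset P_1\subset\cdots$ be the perverse filtration of the Hitchin map.

Write $a,l$ for the arm and leg of a box in a partition. Define $\mathbb H_r(z,w)$ by
$$\sum_\lambda Q^{|\lambda|}\prod_{\square\in\lambda}\frac{(-z^{2a+1}w^{2l+1})^k\,(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}=\operatorname{Exp}\sum_{r\ge1}\frac{\mathbb H_r(z,w)\,Q^r}{(z^2-1)(1-w^2)}.$$

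**Theorem B.** *For all $r\ge1$,*
$$\mathbb H_r(z,w)=(-w)^{kr}z^{\,r^2\deg L+2}\sum_{i,j}\dim\operatorname{gr}^P_jH^i(M_r)\,(-zw)^{-i}w^{2j}.$$

For $L=K_C$, the $P=W$ theorem [MS3, HMMS] identifies $\operatorname{gr}^P_jH^i(M_r)$ with $\operatorname{gr}^W_{2j}H^i$ of the twisted $\mathrm{GL}_r$ character variety. Theorem B is then the mixed Hodge polynomial formula of [HRV, Conjecture 4.2.1].

### 1.3 Previous results and what is new

**The correspondence.** Maulik–Toda [MT] proved it for irreducible cycles on local surfaces, using [MiS, MY]. Migliorini–Shende–Viviani [MSV] proved the Macdonald formula for reduced planar curves. Zhao [Zh] proved it in all classes on $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$, for the underlying perverse sheaves.

Zhao's proof uses that effective classes on these two surfaces are base point free, and shows that every support meets the reduced locus. Both statements fail on every other del Pezzo surface, already for twice a $(-1)$-curve. Theorem A(1) removes the restriction on the surface and also identifies the Hodge modules. Theorem A(2) was known for ample classes on del Pezzo surfaces and for twisted Higgs bundles [MS1, Yua]. We do not use those results or the theorems of [Zh]. We make no sheaf-level claim over divisors that are not negative.

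**The Hausel–Rodriguez-Villegas conjecture.** It was known in rank two and for the $E$-polynomial [HRV], for the Poincaré polynomial [Sch, Mel], and recently for the pure part [SV]. Twisted Poincaré polynomials were computed in [MO]. Chuang–Diaconescu–Pan [CDP] predicted that the full formula and its twisted version should follow from a refined GV/PT correspondence. To my knowledge, Theorem B is new in general rank.

### 1.4 Method

Scaling the fibres of $X$ shows that $\mathcal K_{\chi,\beta}$ is pure, and identifies its class with a count of chains of sheaves on $S$ (§3). The logarithm of this count has four properties (§§3–6):

- it is Verdier self-dual;
- it is rational in $t$ and satisfies a functional equation;
- its stalks satisfy a weight bound;
- over any divisor, it is divisible by the numerator of the zeta function of the normalization.

These properties determine it from its restriction to smooth curves (§7). This last step is modelled on Ngô's support theorem and on the weight argument of [MiS].

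## 2. Conventions

**Grothendieck rings.** We use mixed Hodge modules [Sai], and all functors are derived. We formally adjoin an even object $\mathbb Q(-\frac12)$ of weight one, with class $s$. In Grothendieck groups, $\mathbb L^{1/2}=-s$ and $\mathbb L=s^2$. A pure complex of weight zero is determined by its class, since it is the sum of its shifted perverse cohomology objects, and these are semisimple of distinct weights.

Each $K_0(\mathrm{MHM}(B_\beta))$ is free over $\mathbb Z[\mathbb L^{\pm1}]$. We extend scalars to $\mathbb C(s)$, and call a class *integral* if it is defined over $\mathbb C[s^{\pm1}]$. Convolution and symmetric powers [MSS] make the product over $\beta$ a $\lambda$-ring. We allow Laurent series in $t$ in each class $\beta$. The Adams operations send $s,t$ to $s^n,t^n$, and $\operatorname{Exp},\operatorname{Log}$ denote the plethystic operations. Verdier duality, extended $\mathbb C$-linearly with $s\mapsto s^{-1}$, is a $\lambda$-ring automorphism.

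A variety $f:Y\to B$ has class $[f_!\mathbb Q]$. A finite type stack with affine stabilizers has a class by stratification and the rule $[Y/\mathrm{GL}_n]=[Y]/[\mathrm{GL}_n]$. To *count* objects means to take the class of their moduli stack. By [GLM], finite subsets of a variety $Y$, with each point labelled by an element of $\bigsqcup_{n\ge1}N_n$ and weighted by $t^n$, are counted by
$$\operatorname{Exp}\Big([Y]\cdot\operatorname{Log}\big(1+\textstyle\sum_n[N_n]t^n\big)\Big).\tag{1}$$
The same formula holds over a base.

**The sheaf $\phi$.** Let $\mathbf Y$ be the derived stack of pairs $\mathcal O_S\to F$ with $\dim F\le1$. It is quasi-smooth, and its tangent complex has class
$$\mathbb T=R\Gamma(F)-R\operatorname{Hom}(F,F).$$
By [Tod, Theorem 4.1.3 and §4.2], $P$ is open in the classical truncation of $T^*[-1]\mathbf Y$. The identification is natural under automorphisms of $S$. Scaling the cotangent fibres corresponds to scaling the fibres of $X$.

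We use $\phi$ only through its description on charts ([BBDJS, §6], [Kin, §§2, 4]). Let $\mathbf R$ be open in the derived zero locus of a section of a vector bundle $E$ on a smooth variety $A$. Let $\mathbf R\to\mathbf Y$ be smooth of relative dimension $e$. The section defines a function $f$ on $U=\operatorname{Tot}(E^\vee)$. Then $\tilde P=P\times_{\mathbf Y}\mathbf R$ is open in $\operatorname{Crit}f$, and
$$\phi|_{\tilde P}\cong\phi_f\mathbb Q_U\otimes\mathbb L^{(e-\dim U)/2}.\tag{2}$$
Here $\phi_f\mathbb Q$ is the fibre of $\mathbb Q_{f^{-1}(0)}\to\psi_f\mathbb Q$. The summand of $\phi$ with unipotent monodromy is Verdier self-dual. The other summand will not contribute.

**Properness of $\pi$.** We argue as in [Zh, Lemma 2.2]. A compact integral curve in $X$ lying over a negative curve is contained in the zero section. Let $\bar X=X\cup S_\infty$ be the projective completion, and consider the projective space of stable pairs on $\bar X$ whose class is $\beta$ on the zero section. Suppose the cycle of such a pair pushes forward into $B_\beta$. Then every component meeting $S_\infty$ has positive intersection with $S_\infty$, whose normal bundle is $K^{-1}$. The total intersection is zero, so no component meets $S_\infty$. Thus $P$ is the full preimage of $B_\beta$, and $\pi$ is proper.

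## 3. Localization for an action of weight one

For torus actions that preserve the potential, hyperbolic localization of $\phi$ is due to Descombes [Des]. We need actions that scale the potential.

**Lemma 3.1.** *Let $\mathbb G_m$ act on a smooth affine variety $U$, and let $f(\tau u)=\tau f(u)$. Let $i:U^+\to U$ be the locus where $\lim_{\tau\to0}\tau u$ exists. Let $p:U^+\to U^{\mathbb G_m}$ be the limit map, an affine space bundle of rank $n^+$. Over $U^{\mathbb G_m}\cap\operatorname{Crit}f$ we have*
$$p_!i^*\psi_f\mathbb Q=0,\qquad p_!i^*\phi_f\mathbb Q\cong\mathbb Q\otimes\mathbb L^{n^+}.$$

*Proof.* Let $x$ be a fixed critical point and let $u\in p^{-1}(x)$. Differentiating $f(\tau u)=\tau f(u)$ at $\tau=0$ gives $f(u)=0$. So $p^{-1}(x)\subset f^{-1}(0)$, and the second formula follows from the first.

Let $j:\{f\ne0\}\to U$ be the inclusion. Let $\mathcal L$ be a complex local system of rank one on $\mathbb G_m$, with monodromy $c$. The complex $N=j_*f^*\mathcal L$ pulls back to $\mathcal L\boxtimes N$ under the action map. For such complexes, Braden's theorem [Bra, Theorem 1] identifies $p_!i^*N$ with a direct image of the $!$-restriction of $N$ to the repelling locus. That locus lies in $f^{-1}(0)$, where the $!$-restriction of $N$ is zero. Hence $H^*_c(p^{-1}(x),N)=0$.

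On $f^{-1}(0)$, the complex $N$ is the fibre of $cT-1$ acting on $\psi_f\mathbb C$, where $T$ is the monodromy. So $cT-1$ is invertible on the finite-dimensional space $H^*_c(p^{-1}(x),\psi_f\mathbb C)$ for every $c\in\mathbb C^*$. This space is therefore zero. ∎

For a virtual representation $V$ of $\mathbb G_m$, put $\operatorname{ind}V=\operatorname{rk}V^{>0}-\operatorname{rk}V^{\le0}$. If $\tau$ denotes the character of weight one, then $\operatorname{ind}(\tau V^\vee)=-\operatorname{ind}V$.

**Proposition 3.2.** *Let $\mathbb G_m$ act on $S$, possibly trivially, with a linearized ample line bundle. Let $\sigma$ be the induced action on $P$, multiplied by the scaling of the fibres of $X$. Let $\Phi$ be a connected component of $P^\sigma$, with attracting set $i:\Phi^+\to P$ and limit map $p:\Phi^+\to\Phi$. Then*
$$p_!i^*\phi\cong\mathbb Q_\Phi\otimes\mathbb L^{\operatorname{ind}(\mathbb T)/2}.$$
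*The non-unipotent summand of $\phi$ contributes zero.*

*Proof.* **Step 1: a global equivariant chart.** Fix $m\gg0$. Restrict $\mathbf Y$ to $m$-regular sheaves of the given numerical class; this open substack contains the image of $P$. Let $\mathbf R_0\to\mathbf Y$ be the $\mathrm{GL}_n$-torsor of bases of $H^0(F(m))$, and put $\Gamma=\mathrm{GL}_n\times\mathbb G_m$.

The truncation of $\mathbf R_0$ is affine over an open subscheme of a Quot scheme. So for $m'\gg0$, the quotient $\mathbb C^n\otimes H^0(\mathcal O(m'))\to H^0(F(m+m'))$ defines an equivariant affine morphism from $\mathbf R_0$ to an invariant open subset of a Grassmannian. The forms of large degree vanishing on the complement define an equivariant affine morphism from this open subset to a projective space.

Over that projective space, the affine variety of rank one idempotent matrices is a torsor under a vector bundle (Jouanolou's trick). Pulling it back gives an affine quasi-smooth derived $\Gamma$-scheme $\mathbf R$, which is a vector bundle torsor over $\mathbf R_0$.

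Since $\Gamma$ is reductive, equivariant vector bundles on affine schemes are projective objects. Embed $\mathbf R$ in a representation $A_0$. On the truncation, the derived conormal bundle is the image of an equivariant idempotent endomorphism of $W\otimes\mathcal O$, for some representation $W$. This defines a map to the smooth affine variety $A_1$ of idempotents in $\operatorname{End}W$. By smoothness, the map extends equivariantly to $\mathbf R$.

The conormal bundle of $\mathbf R$ in $A=A_0\times A_1$ is the previous one plus $\Omega_{A_1}$. It is therefore the restriction of an equivariant bundle $E^\vee$ on $A$. Lift the map from $E^\vee$ onto the conormal bundle to a map $E^\vee\to\operatorname{fib}(\mathcal O_A\to\mathcal O_{\mathbf R})$. We obtain an invariant section of $E$ and a closed immersion of $\mathbf R$ into its derived zero locus. This immersion induces an isomorphism on cotangent complexes, so it is also open.

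Thus (2) holds on a single affine $\Gamma$-equivariant chart $(U,f)$, with $\tilde P\to P$ surjective.

**Step 2: descent.** On $\Phi$, the bundle $H^0(F(m))$ is graded. Twist $\sigma$ by the cocharacter of $\mathrm{GL}_n$ that makes graded bases fixed. This gives an action on $U$ for which $f$ has weight one.

Let $\tilde\Phi\subset\tilde P$ be the fixed locus over $\Phi$. The map $\tilde\Phi\to\Phi$ is a torsor under a Levi subgroup composed with an affine space bundle. It is therefore smooth and surjective, with connected fibres.

Equivariant vector bundles and their torsors over an affine scheme contracted to its fixed locus are pulled back from that locus. Apply this to the two stages of $\tilde P\to P$. It shows that $\tilde\Phi^+\to\tilde\Phi\times_\Phi\Phi^+$ is an affine space bundle of rank $e^+=\operatorname{rk}T_{\mathbf R/\mathbf Y}^{>0}$.

By (2) and Lemma 3.1, the pullback of $p_!i^*\phi$ to $\tilde\Phi$ is the constant object
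$$\mathbb L^{\,n^+-e^++(e-\dim U)/2}=\mathbb L^{(\operatorname{ind}T_U-\operatorname{ind}T_{\mathbf R/\mathbf Y})/2}.$$
We have $T_U=T_A+\tau E^\vee$ and $\mathbb T=T_A-E-T_{\mathbf R/\mathbf Y}$, so the exponent is $\operatorname{ind}(\mathbb T)/2$. Being constant descends along a smooth surjection with connected fibres. The last assertion follows from the vanishing for $\psi_f$ in Lemma 3.1. ∎

A *chain* is a finite, possibly empty, sequence of nonzero pure one-dimensional sheaves $F_0,F_1,\dots$ on $S$, with maps
$$\mathcal O_S\to F_0,\qquad F_{j-1}\otimes K^{-1}\to F_j$$
whose cokernels have finite length. Put $v(F)=\mathbb L^{-[F]^2/2}t^{\chi(F)}$. Let $\mathsf Z$ count chains with weight $\prod_j v(F_j)$, placing each chain over the sum of its support divisors. This definition makes sense over all of $\operatorname{Div}(S)$. Over $B$, write
$$\operatorname{Log}\mathsf Z=\sum_\beta\mathsf F_\beta,\qquad y=st.$$

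**Corollary 3.3.** *The complex $\mathcal K_{\chi,\beta}$ is self-dual and pure of weight zero, and*
$$\mathsf Z=\sum_{\chi,\beta}[\mathcal K_{\chi,\beta}]\,\mathbb L^{\chi/2}t^\chi.$$
*The coefficients of $\mathsf F_\beta$, as a series in $y$, are integral and self-dual.*

*Proof.* Take the trivial action on $S$. The fixed pairs are exactly the chains, with $F=\bigoplus F_j$ and $F_j$ of weight $-j$. The term $R\Gamma(F)$ has index $-\chi$. The form $\chi(F_i,F_j)=-[F_i]\cdot[F_j]$ is symmetric, so the off-diagonal terms of $R\operatorname{Hom}(F,F)$ cancel in the index. Hence $\operatorname{ind}\mathbb T=-\chi-\sum[F_j]^2$.

The map $\pi$ is proper and invariant, and $P$ has a linearized ample bundle. So the attracting sets filter $P$. By Proposition 3.2, $\mathcal K_{\chi,\beta}$ is an iterated extension of the complexes $\pi_!\mathbb Q_\Phi\otimes\mathbb L^{\operatorname{ind}(\mathbb T)/2}$. This gives its class and shows that it has weights at most zero. Only the unipotent summand of $\phi$ contributes, so $\mathcal K_{\chi,\beta}$ is self-dual, and hence pure. Finally, $\mathbb L^{\chi/2}t^\chi=(-y)^\chi$, and duality commutes with $\operatorname{Log}$. ∎

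## 4. Rationality

This section is an elementary version, on the surface, of the wall-crossing arguments of Toda and Bridgeland. Fix a polarization $H$ and an integer $d$, and work modulo classes of $H$-degree greater than $d$. For a class $\mathcal T$ of pure one-dimensional sheaves, including $0$, let $\mathsf M_{\mathcal T}$ count its objects with weight $v(F)$. Let $\Theta_{\mathcal T}$ count them with weight $\mathbb L^{h^0(F)}v(F)$.

**Proposition 4.1.** *Work over any open submonoid of $\operatorname{Div}(S)$ closed under taking subdivisors. Suppose that $\mathcal T$ is closed under extensions and pure quotients, and contains the terms of all chains of degree at most $d$. Suppose that in each class it is parametrized by stacks of finite type, one for each $\chi$, with $\chi$ bounded below. Then $\Theta_{\mathcal T}=\mathsf Z\,\mathsf M_{\mathcal T}$.*

*Proof.* Let $\Theta_r$ count the following data, with weight $v(G)\prod v(F_j)$: a chain $F_0,\dots,F_{r-1}$, a sheaf $G\in\mathcal T$, and an arbitrary map $F_{r-1}\otimes K^{-1}\to G$. For $r=0$ the source of the map is $\mathcal O_S$. Thus $\Theta_0=\Theta_{\mathcal T}$, and $\Theta_r=0$ for $r>d$.

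The locus where the map is zero contributes $\mathsf Z_r\mathsf M_{\mathcal T}$, where $\mathsf Z_r$ counts chains of length $r$. Otherwise let $F_r\subset G$ be the saturation of the image, and let $G'=G/F_r$. We obtain a chain of length $r+1$, an object $G'\in\mathcal T$, and an arbitrary extension of $G'$ by $F_r$.

By Riemann–Roch and Serre duality, the stack of these extensions has class
$$\mathbb L^{\operatorname{ext}^1(G',F_r)-\hom(G',F_r)}=\mathbb L^{[F_r]\cdot[G']}\,[\operatorname{Hom}(F_r\otimes K^{-1},G')].$$
This holds in families after stratifying so that the dimensions are constant. Since $v(G)\mathbb L^{[F_r]\cdot[G']}=v(F_r)v(G')$, we get $\Theta_r=\mathsf Z_r\mathsf M_{\mathcal T}+\Theta_{r+1}$. Sum over $r$. ∎

Now work over $B$, with slope $\mu(F)=\chi(F)/(H\cdot[F])$. Tensoring by $K$ strictly lowers the slope of every pure sheaf with negative support. So for semistable $F',F''$ with $\mu(F')\ge\mu(F'')$,
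$$\operatorname{Ext}^2(F'',F')=\operatorname{Hom}(F',F''\otimes K)^\vee=0.\tag{3}$$

In particular, the semistable sheaves of slope $\mu$ form a category with vanishing $\operatorname{Ext}^2$ and symmetric Euler form. For such a category of sheaves, the Donaldson–Thomas class on the coarse moduli space is the class of the intersection complex of the closure of the stable locus ([Mei, Theorem 1.1]; see also [BDINP, Theorems 1.2.7, 10.2.7]). Pushing this identity to $B$ gives
$$\operatorname{Log}\mathsf M_{\{\mu\}}=\sum_{\chi=\mu H\cdot\beta}a_{\beta,\chi}t^\chi,\qquad a_{\beta,\chi}=\frac{\Omega_{\beta,\chi}}{s^{-1}-s},\qquad\Omega_{\beta,\chi}=[h_*\mathrm{IC}].$$
Here a set of slopes used as a subscript stands for the sheaves whose Harder–Narasimhan slopes lie in that set.

The class $\Omega_{\beta,\chi}$ is integral and self-dual. Tensoring by $H$ shows that it has period $H\cdot\beta$ in $\chi$. The duality $F^D=\mathcal Ext^1(F,K)$ shows that it is even in $\chi$.

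**Proposition 4.2.** *Put $e=H\cdot\beta$. For $c\gg0$,*
$$\mathsf F_\beta=(\text{a Laurent polynomial})+\sum_{\chi>ce}a_{\beta,\chi}(\mathbb Lt)^\chi-\sum_{\chi\ge-ce}a_{\beta,\chi}t^\chi.\tag{4}$$
*Thus $(1-t^e)(1-\mathbb L^et^e)\mathsf F_\beta$ is a Laurent polynomial. As a rational function, $\mathsf F_\beta$ is invariant under $y\mapsto y^{-1}$.*

*Proof.* Take $d=e$. A pure quotient of a term $F_j$ of a chain contains some $\mathcal O_D\otimes K^{-j}$ with finite colength, where $j<d$ and $H\cdot D\le d$. So for $c\gg0$, all terms of chains have $\mu_{\min}\ge-c$. This includes the sheaves $\mathcal O_D$.

If $\mu_{\min}(F)>c$, then $\mu_{\max}(F^D)<-c$, so $H^1(F)^\vee=H^0(F^D)=0$. The Harder–Narasimhan filtration and (3) therefore give
$$\Theta_{[-c,\infty)}(t)=\mathsf M_{(c,\infty)}(\mathbb Lt)\,\Theta_{[-c,c]}(t),\qquad\mathsf M_I=\prod_{\mu\in I}\mathsf M_{\{\mu\}}.$$
Proposition 4.1 now gives (4). The Laurent polynomial is the $\beta$-part of $\operatorname{Log}\Theta_{[-c,c]}$.

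The substitution $y\mapsto y^{-1}$ is $t\mapsto1/(\mathbb Lt)$. It preserves $\Theta_{[-c,c]}$, because $h^0(F^D)=h^0(F)-\chi(F)$. It sends the first sum in (4) to $\sum_{\chi<-ce}a_{\beta,\chi}t^\chi$. By periodicity, this is the same rational function as $-\sum_{\chi\ge-ce}a_{\beta,\chi}t^\chi$. So the last two terms of (4) are exchanged. ∎

## 5. Local factors

Factoring a count into local terms for each generic Jordan type is in the spirit of [Mel].

Given a chain, put $F'_j=F_j\otimes K^j$. The composite $\mathcal O_S\to F'_j$ has image $\mathcal O_{D_j}$, where $D_j$ is the support divisor of $F_j$, and $D_0\ge D_1\ge\cdots$. For fixed $D_\bullet$, a chain is the same as a collection of pure overmodules $\mathcal O_{D_j}\subset F'_j$ of finite colengths $n_j$, to which the restrictions $\mathcal O_{D_j}\to\mathcal O_{D_{j+1}}$ extend. Its Euler characteristic is
$$\chi=\sum_j\Big(n_j-\tfrac12D_j^2-(j+\tfrac12)K\cdot D_j\Big).\tag{5}$$

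The overmodules are chosen independently at each point, and depend only on completed local rings. The *local factor* at a point counts the choices there with weight $t^{\sum n_j}$.

At a smooth point of $(D_0)_{\rm red}$ there are coordinates $x,x_1$ with $D_j=\{x_1^{\lambda_j}=0\}$, for a partition $\lambda$. Call the local factor $N_\lambda(t)$. The boxes of $\lambda$ are the pairs $(i,j)$ with $0\le i<\lambda_j$. Such a box has arm $a=\lambda_j-i-1$, leg $l=\lambda'_i-j-1$, and content $i-j$.

**Proposition 5.1.** *In $K_0(\mathrm{MHS})[[t]]$,*
$$N_\lambda(t)=\prod_{\square\in\lambda}\frac1{1-\mathbb L^at^{a+l+1}}.$$

*Proof.* Take $S=\mathbb P^1\times\mathbb P^1$, $C=\mathbb P^1\times\{0\}$ and $m=|\lambda|$. A point of $\pi^{-1}(mC)$ consists of a rank $m$ bundle $E$ on $\mathbb P^1$, commuting nilpotent maps $\theta_1:E\to E$ and $\theta_2:E(2)\to E$, and a section that generically generates $E$ under these maps. Its generic fibre is an ideal $I\subset\mathbb C(x)[x_1,x_2]$ of colength $m$ supported at the origin.

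For $N\ge0$, Proposition 3.2 applies to the action
$$\sigma_N:(\theta_1,\theta_2)\mapsto(\tau^{-N}\theta_1,\tau^{N+1}\theta_2).$$
A pair lies over $mC$ if and only if its limit does. We compare $N=0$ with a fixed $N>m$.

**The limit of $I$ is the same for both actions.** The limit is spanned by the initial forms of lowest weight, where $x_1^ix_2^j$ has weight $\omega_{ij}=iN-j(N+1)$.

View $I$ in $\mathbb C(x)[[x_1]][x_2]$. It has a basis over $\mathbb C(x)[[x_1]]$ of the form
$$f_j=x_1^{\nu_j}x_2^j+(\text{terms of lower degree in }x_2),$$
for a partition $\nu$ of $m$. The element $x_1^{\nu_j-\nu_{j+1}}f_{j+1}-x_2f_j$ is a combination of $f_0,\dots,f_j$. By induction, $x_1^{\nu_j}$ divides $f_j$; this is Lazard's argument. So the initial form of $f_j$ is $x_1^{\nu_j}x_2^j$ for every $N\ge0$. By colength, the limit is the monomial ideal of $\nu$.

The limit of $I$ is the generic ideal of the limiting pair. Let $P^\lambda_\chi$ be the set of pairs with $\nu=\lambda$. We can therefore compute $\sum_\chi[H^*_c(P^\lambda_\chi,\phi)]\mathbb L^{\chi/2}t^\chi$ with either action. By (1), the action $\sigma_0$ gives a monomial times
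$$\operatorname{Exp}\big((1+\mathbb L)\operatorname{Log}N_\lambda\big).\tag{6}$$

**The fixed points for $N>m$.** Monomials of degree less than $m$ now have distinct weights. A fixed pair of type $\lambda$ is therefore a sum of line bundles
$$E=\bigoplus_{b=(i,j)\in\lambda}E_b,\qquad E_b=\mathcal O(2j)(W_b),$$
where $E_b$ has weight $\omega_b$ and the effective divisors $W_b$ increase weakly along rows and columns. These are the double nested Hilbert schemes of [Mon].

Let $\epsilon(n)=1$ for $n>0$, and $\epsilon(n)=-1$ otherwise. Then
$$\operatorname{ind}\mathbb T=\sum_b\epsilon(\omega_b)\chi(E_b)-\sum_{b',b}\big(\epsilon(\omega_b-\omega_{b'})-\epsilon(\omega_b-\omega_{b'}-N)\big)\chi(E_{b'},E_b).$$
This is affine linear in the numbers $\deg W_b$. Put $\delta=\omega_b-\omega_{b'}$ and use $\epsilon(-n)=-\epsilon(n+1)$. The coefficient of $\deg W_b$ is
$$\epsilon(\omega_b)-\sum_{b'\in\lambda}\big(\epsilon(\delta)-\epsilon(\delta-N)-\epsilon(\delta+N+1)+\epsilon(\delta+1)\big)=\sum_cm_c\,\epsilon(\omega_b-\omega_c),\tag{7}$$
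where $\sum_cm_cX^c=1-(1-X_1)(1-X_2)\sum_{b'\in\lambda}X^{b'}$.

Follow the boundary of $\lambda$ from $(0,\infty)$ to $(\infty,0)$. Each step raises the content by one. We have $m_c=1$ where the path turns from vertical to horizontal, $m_c=-1$ at the opposite turns, and $m_c=0$ elsewhere. For a turning point $c$ and a box $b$, the inequality $\omega_b>\omega_c$ holds exactly when the content of $c$ is at most that of $b$.

Put $\eta_n=1$ if the step leaving content $n$ is horizontal, and $\eta_n=0$ otherwise. Then (7) equals $2\eta_n-1$, where $n$ is the content of $b$. Including the factor $\mathbb L^{\chi/2}t^\chi$, each point of $W_b$ has weight $q_n=\mathbb L^{\eta_n}t$.

**The hook product.** At each point of $\mathbb P^1$, the multiplicities of the $W_b$ form a reverse plane partition of shape $\lambda$. Gansner's formula [Gan] says that reverse plane partitions, with weight $q_n$ for each unit in a box of content $n$, have generating function
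$$\prod_{\square\in\lambda}\Big(1-\prod_{b\in\operatorname{hook}(\square)}q_{\operatorname{content}(b)}\Big)^{-1}.$$
The contents in the hook of $(i,j)$ index the boundary steps from $(i+1,\lambda'_i)$ to $(\lambda_j,j)$. Exactly $a$ of these are horizontal, so the inner product is $\mathbb L^at^{a+l+1}$.

Thus $\sigma_N$ gives a monomial times $\operatorname{Exp}\big((1+\mathbb L)\sum_\square\mathbb L^at^{a+l+1}\big)$. This series and (6) both have constant term one, so they are equal. Since $1+\mathbb L$ is not a zero divisor, the proposition follows. ∎

Let $Y$ be a smooth open part of $(D_0)_{\rm red}$ along which the partition is $\lambda$. Étale coordinates identify the local problems piecewise over $Y$. By (1), the contribution of $Y$ is
$$\prod_{\square\in\lambda}\zeta_Y(\mathbb L^at^{a+l+1}),\qquad\zeta_Y(t)=\operatorname{Exp}([Y]t).\tag{8}$$

At singular points we need much less.

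**Lemma 5.2.** *Let $D_\bullet$ and a point be defined over a field $\Bbbk$ of characteristic zero. In the completed Grothendieck ring of $\Bbbk$-varieties, the local factor is a polynomial over $K_0(\mathrm{Var}_\Bbbk)[\mathbb L^{-1}]$ divided by a product of terms $1-\mathbb L^at^b$, with $b\ge0$ and $(a,b)\ne(0,0)$.*

*Proof.* We use the cone integral method of [dSL]. Choose formal coordinates $x,x_1$ such that $x$ vanishes on no branch of $D_0$. Then $\Lambda=\bigoplus_j\widehat{\mathcal O}_{D_j}$ is free of finite rank $n$ over $O=\Bbbk[[x]]$.

The local factor counts lattices containing $\Lambda$ that are stable under $x_1$, the projections to the summands, and the restriction maps. Dually, it counts sublattices of $O^n$ stable under finitely many matrices $A_i\in M_n(O)$.

The lattice $MO^n$ is stable exactly when $\det M$ divides every $\operatorname{adj}(M)A_iM$. The matrices $M$ spanning a given lattice of colength $r$ have motivic volume $[\mathrm{GL}_n]\mathbb L^{-n^2-nr}$. So the local factor is
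$$\frac{\mathbb L^{n^2}}{[\mathrm{GL}_n]}\sum_{r\ge0}\operatorname{vol}\{M:\operatorname{ord}\det M=r\le\operatorname{ord}(\operatorname{adj}(M)A_iM)\ \text{for all }i\}\,(\mathbb L^nt)^r.$$
These sets form a bounded definable family in the Denef–Pas language with coefficients in $\Bbbk((x))$. The volume series of such a family is rational with denominators of the stated form [CL, §14.4; see §16 for the comparison with geometric volume]. ∎

## 6. The logarithm at a generic point

Let $\Delta\subset B_\beta$ be an irreducible closed subvariety, and let $D=\sum_{i\in I}m_iC_i$ be its geometric generic divisor.

Let $R$ be the Grothendieck ring of polarizable variations of Hodge structure on dense open subsets of $\Delta$, with complex coefficients and with $s$ adjoined. It is graded by weight. Write $\operatorname{wt}$ for the largest weight occurring in a class. An integral class $x$ on $B_\beta$ has a generic restriction $x_\Delta\in R$. A variety of dimension $n$ over $\mathbb C(\Delta)$ has a class in $R$ with weights at most $2n$.

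Let $\tilde V=\bigoplus_iH^1(\tilde C_i)$ be the variation given by the normalizations of the components, and let $2\tilde g$ be its rank. Put
$$\mathsf P(t)=\sum_j(-t)^j[\wedge^j\tilde V],\qquad\rho=K\cdot\beta+1-\tilde g.$$

**Lemma 6.1.** *We have $\rho\le-\dim\Delta$, with strict inequality unless $D$ is integral.*

*Proof.* At a general member $C$ of a family of integral curves of constant geometric genus, the tangent space embeds in $H^0(\tilde C,K_{\tilde C}\otimes K^{-1})$. This is the classical adjoint condition; see [DS]. If $K\cdot C<0$, this space has dimension $g(\tilde C)-1-K\cdot C$. Applying this to the components of $D$ gives
$$\dim\Delta\le\tilde g-|I|-\sum_iK\cdot C_i\le\tilde g-1-K\cdot\beta.$$
The second inequality is strict unless $|I|=1$ and $m_i=1$. ∎

**Lemma 6.2.** *Let $x\ne0$ be an integral self-dual class. Let $\Delta$ be maximal among the supports of the simple Hodge modules occurring in $x$. Then $x_\Delta\ne0$, and its weights are symmetric about $-\dim\Delta$.*

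*Proof.* Only the simple modules with support $\Delta$ contribute to $x_\Delta$. They give distinct simple variations. Duality acts on these by $W\mapsto W^\vee(\dim\Delta)$. ∎

For a Laurent series $f=\sum f_ny^n$ over $R$, put $\|f\|=\sup_n(\operatorname{wt}f_n-n)$. Then
$$\|ff'\|\le\|f\|+\|f'\|,\qquad\|y\|=-1,\qquad\|t\|=-2,\qquad\|\mathbb Lt\|=0.$$

**Lemma 6.3.** *On $\Delta$ we have $\|\mathsf F_\beta\|\le K\cdot\beta$. If $D$ is integral, then*
$$\Big\|\mathsf F_\beta-\frac{\mathbb L^{-\beta^2/2}t^{1-g_\beta}}{1-\mathbb Lt}\Big\|<K\cdot\beta.$$

*Proof.* Pure overmodules of $\mathcal O_{D_j}$ of colength $n$ are parametrized by $\operatorname{Hilb}^n(D_j)$ [PT, Appendix B]. This has dimension at most $n$, because the punctual Hilbert scheme of length $r$ on a smooth surface has dimension $r-1$ [Bri].

So chains with given $D_\bullet$ and $n_\bullet$ form a space of dimension at most $\sum n_j$. By (5), their contribution to the coefficient of $y^\chi$ in $\mathsf Z$ has weights at most
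$$2\sum_jn_j-\sum_jD_j^2-\chi=\chi+\sum_j(2j+1)K\cdot D_j\le\chi+K\cdot\beta.$$
This bound holds on all stalks and is additive in $(\chi,\beta)$. It is therefore preserved by convolutions and symmetric powers, and so by $\operatorname{Log}$.

If $D$ is integral, it has no nontrivial decomposition. Then $\mathsf F_\beta=\mathbb L^{-\beta^2/2}\sum_n[\operatorname{Hilb}^n(D)]t^{n+1-g_\beta}$ on $\Delta$. The scheme $\operatorname{Hilb}^n(D)$ is geometrically irreducible of dimension $n$ [AIK]. Its class is thus $\mathbb L^n$ plus terms of lower weight. ∎

### Traces

To prove divisibility by $\mathsf P$, we use traces in a Tannakian group in place of Frobenius traces.

Only countably many variations on open subsets of $\Delta$ occur below. Let $G$ be the complex pro-reductive group of the semisimple Tannakian category generated by their weight graded pieces, with fibre functor at a very general point. The group $G$ permutes the sheets of the finite covers of $\Delta$ that occur. A variation on such a cover is a representation of the stabilizer of a sheet. In particular, $G$ permutes the components and the singular points of $D$.

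For $\gamma\in G$, let $\ell$ be the scalar by which it acts on $\mathbb Q(-1)$. A choice of square root of $\ell$ gives a ring homomorphism $\operatorname{tr}_\gamma:R\to\mathbb C$. For $\gamma^n$ we use the $n$th power of that square root. Call $\gamma$ *general* if $\ell$ is not a root of unity and no eigenvalue $\alpha$ of $\gamma$ on $\tilde V$ satisfies $\alpha^b=\ell^a$ with integers $a$ and $b>0$.

**Lemma 6.4.** *A class in $R$ is zero if its trace vanishes at every general $\gamma$, for both square roots.*

*Proof.* Characters determine semisimple representations. So it suffices to show that general elements are Zariski dense in each sufficiently large algebraic quotient $G'$ of $G$. There are countably many forbidden equations, and we show that none holds on a whole component of $G'$.

Let $\mathbf h:\mathbb G_m^2\to G'$ act by $u_1^pu_2^q$ on Hodge type $(p,q)$. Representations of $\pi_0(G')$ are variations of type $(0,0)$, in which every sub-local system is a subvariation. Hence monodromy surjects onto $\pi_0(G')$.

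Transport along a loop deforms $\mathbf h$ continuously to its conjugate by the monodromy. Homomorphisms from a torus in a connected family are conjugate under the identity component. It follows that every component of $G'$ contains an element $\gamma_0$ commuting with $\mathbf h$.

For $\gamma=\gamma_0\mathbf h(u_1,u_2)$, each eigenvalue on $\tilde V$ is a nonzero constant times $u_1$ or $u_2$, while $\ell$ is a nonzero constant times $u_1u_2$. So no forbidden equation holds identically. ∎

**Proposition 6.5.** *Let $\mathsf Q$ be a product of terms $1-\mathbb L^at^b$ with $b>0$, such that $\mathsf Q\mathsf F_\beta$ is a Laurent polynomial. Then $\mathsf P$ divides $(\mathsf Q\mathsf F_\beta)_\Delta$ in $R[t^{\pm1}]$.*

*Proof.* Fix a general $\gamma$. Let $\mathcal O_\gamma$ be the ring $\mathbb C[t^{\pm1}]$ with all $1-\ell^at^b$ inverted, for $b>0$. For $\mathbf m\in\mathbb N^I$, write $\mathsf Z_{\mathbf m}$ and $\mathsf F_{\mathbf m}$ for the restrictions of $\mathsf Z$ and $\operatorname{Log}\mathsf Z$ to the divisor with multiplicities $\mathbf m$. If $\gamma$ fixes $\mathbf m$, put
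$$p_{\gamma,\mathbf m}(t)=\det\Big(1-t\gamma\ \Big|\bigoplus_{i\in\operatorname{supp}\mathbf m}H^1(\tilde C_i)\Big).$$

**Step 1: $\operatorname{tr}_\gamma\mathsf Z_{\mathbf m}\in p_{\gamma,\mathbf m}\mathcal O_\gamma$.** Only sequences $D_\bullet$ fixed by $\gamma$ contribute to the trace, and there are finitely many. Each contributes a monomial times the contributions of the singular points and of the smooth locus.

A $\gamma$-orbit of $n$ singular points contributes the trace of $\gamma^n$ on one local factor, evaluated at $t^n$. By Lemma 5.2 this lies in $\mathcal O_\gamma$. Here we use that Hodge realization extends to the completed Grothendieck ring, with values in the completion of $R$ by weight.

The smooth locus contributes the product of the expressions (8) over the partitions $\lambda$ that occur. For a smooth curve $Y$,
$$\operatorname{tr}_\gamma\zeta_Y(t)=\frac{\det(1-t\gamma\mid H^1_c(Y))}{\det(1-t\gamma\mid H^0_c(Y)\oplus H^2_c(Y))}.$$
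The denominator is a product of terms $1-t^n$ and $1-\ell^nt^n$. So every factor of (8) has trace in $\mathcal O_\gamma$. Each nonempty partition has a box with $a=l=0$, which contributes $\zeta_Y(t)$ itself. The weight one part of $H^1_c(Y)$ is $H^1$ of the smooth completion of $Y$. These boxes therefore supply the factor $p_{\gamma,\mathbf m}$.

**Step 2: $\operatorname{tr}_\gamma\mathsf F_{\mathbf m}\in p_{\gamma,\mathbf m}\mathcal O_\gamma$.** The trace formula for a symmetric algebra gives
$$\sum_{\gamma\mathbf m=\mathbf m}\operatorname{tr}_\gamma\mathsf Z_{\mathbf m}(t)\,Q^{\mathbf m}=\exp\sum_{n\ge1}\frac1n\sum_{\gamma^n\mathbf m'=\mathbf m'}\operatorname{tr}_{\gamma^n}\mathsf F_{\mathbf m'}(t^n)\,Q^{\mathbf m'+\gamma\mathbf m'+\dots+\gamma^{n-1}\mathbf m'}.$$
We use induction on the total multiplicity of $\mathbf m$, for all powers of $\gamma$ at once. The difference $\operatorname{tr}_\gamma(\mathsf Z_{\mathbf m}-\mathsf F_{\mathbf m})$ is a linear combination of products of terms $\operatorname{tr}_{\gamma^n}\mathsf F_{\mathbf m'}(t^n)$ with smaller $\mathbf m'$. By induction, each such term lies in $p_{\gamma^n,\mathbf m'}(t^n)\mathcal O_\gamma$.

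Consider a $\gamma$-orbit of size $r$ in $\operatorname{supp}\mathbf m$. It contributes $\det(1-t^r\gamma^r\mid H^1(\tilde C_i))$ to $p_{\gamma,\mathbf m}$, for any $i$ in the orbit. In each product, some $\mathbf m'$ has such an $i$ in its support. Then $p_{\gamma^n,\mathbf m'}(t^n)$ contains the factor $\det(1-t^{r'}\gamma^{r'}\mid H^1(\tilde C_i))$, where $r'=\operatorname{lcm}(r,n)$. This is divisible by the previous determinant. Distinct orbits use distinct factors, so the claim follows.

**Step 3.** Since $\gamma$ is general, $\operatorname{tr}_\gamma\mathsf P$ is coprime to every $1-\ell^at^b$. By Step 2, it divides $\operatorname{tr}_\gamma(\mathsf Q\mathsf F_\beta)$ in $\mathbb C[t^{\pm1}]$. The first and last coefficients of $\mathsf P$ are the units $1$ and $\mathbb L^{\tilde g}$, so we can divide by $\mathsf P$ with remainder over $R$. The remainder has zero trace at every general $\gamma$. It vanishes by Lemma 6.4. ∎

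## 7. Proof of Theorem A

Fix $\beta\ne0$. Put $e=H\cdot\beta$ and $\Omega_\chi=\Omega_{\beta,\chi}$.

### Step 1: $\Omega_\chi$ is independent of $\chi$

Let $\xi\ne1$ be an $e$th root of unity, and put $x=\sum_{\chi\bmod e}\xi^\chi\Omega_\chi$. We must show that this self-dual class is zero. Suppose not, and choose $\Delta$ as in Lemma 6.2.

By (4), for $\chi\gg0$ the coefficient of $y^\chi$ in $\mathsf F_\beta$ is
$$-(s^{\chi-1}+s^{\chi-3}+\dots+s^{1-\chi})\,\Omega_\chi.$$
Lemma 6.3 gives $\operatorname{wt}\,(\Omega_\chi)_\Delta\le K\cdot\beta+1$. If $D$ is integral, it also shows that the part of weight $K\cdot\beta+1$ is independent of $\chi$, so that this part cancels in $x$. If $D$ is not integral, Lemma 6.1 is strict. In both cases,
$$\operatorname{wt}x_\Delta<\tilde g-\dim\Delta.\tag{9}$$

Now evaluate $(1-t^e)(1-\mathbb L^et^e)\mathsf F_\beta$ at $t=\xi$. By (4), the value is $(\mathbb L^e-1)x/(s^{-1}-s)$. By Proposition 6.5, its restriction to $\Delta$ is divisible by $\mathsf P(\xi)$.

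Choose a general $\gamma$ with $\operatorname{tr}_\gamma x_\Delta\ne0$. Apply the homomorphism $R\to\mathbb C[u^{\pm1}]$ that equals $u^n\operatorname{tr}_\gamma$ in weight $n$. It sends $\mathsf P(\xi)$ to $\prod_\alpha(1-\xi\alpha u)$, which has $2\tilde g$ nonzero roots counted with multiplicity. None of these is a root of $\ell^eu^{2e}-1$, because $\alpha^{2e}\ne\ell^e$. So this product divides the nonzero image of $x_\Delta$.

The largest and smallest weights of $x_\Delta$ therefore differ by at least $2\tilde g$. They are symmetric about $-\dim\Delta$, which contradicts (9).

Write $\Omega$ for the common value of the $\Omega_\chi$. By Proposition 4.2 and Corollary 3.3,
$$\mathsf W=y^{-1}(1-t)(1-\mathbb Lt)\,\mathsf F_\beta=(y+y^{-1}-s-s^{-1})\,\mathsf F_\beta$$
is a Laurent polynomial in $y$. It has integral self-dual coefficients and is invariant under $y\mapsto y^{-1}$. Its value at $t=1$ is $-\Omega$.

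### Step 2: a strict weight bound

We claim that if $\Delta\cap U_\beta=\emptyset$, then every coefficient of $\mathsf W_\Delta$, as a polynomial in $y$, has weights less than $-\dim\Delta$.

The polynomial $y^{-\tilde g}\mathsf P$ has coefficients of weight zero in the variable $y$. The polarization of $\tilde V$ makes it invariant under $y\mapsto y^{-1}$. By Proposition 6.5,
$$\mathsf W_\Delta=y^{-\tilde g}\mathsf P\cdot\mathsf W',\qquad\mathsf W'=\sum_n\mathsf W'_ny^n,\qquad\mathsf W'_n=\mathsf W'_{-n}.$$

As a power series, $\mathsf P^{-1}$ satisfies $\|\mathsf P^{-1}-1\|<0$. Lemma 6.3 gives $\|\mathsf W_\Delta\|\le K\cdot\beta+1$, so $\|\mathsf W'\|\le\rho$. By symmetry,
$$\operatorname{wt}\mathsf W'_n\le\rho-|n|.$$
If $D$ is not integral, then $\rho<-\dim\Delta$, and the claim follows.

If $D$ is integral, it is singular, so $\tilde g<g_\beta$. The second part of Lemma 6.3 gives
$$\big\|\mathsf W'-\mathbb L^{-\beta^2/2}s^{g_\beta-1}y^{\tilde g-g_\beta}\big\|<\rho.$$
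Hence $\operatorname{wt}\mathsf W'_0<\rho$. All the $\mathsf W'_n$ then have weights less than $\rho\le-\dim\Delta$, and the claim follows again.

### Step 3: conclusion

Put
$$\mathsf W^{\rm GV}=y^{-1}(1-t)(1-\mathbb Lt)[\mathcal A_\beta]=\sum_j\mathbb L^{-\beta^2/2}s^{g_\beta-1-j}[\mathcal I_{\beta,j}]\,y^{j-g_\beta}.$$
Up to sign, each coefficient is the class of the intersection complex of $\wedge^jV_\beta$, normalized to be perverse of weight zero. It is self-dual. If $\Delta\cap U_\beta=\emptyset$, its generic stalk on $\Delta$ lies in degrees less than $-\dim\Delta$, so it has weights less than $-\dim\Delta$.

Over $U_\beta$, a chain is an effective divisor on a smooth curve. Macdonald's formula for symmetric products gives $\mathsf W=\mathsf W^{\rm GV}$ there.

Suppose that some coefficient $x$ of $\mathsf W-\mathsf W^{\rm GV}$ is nonzero. Lemma 6.2 gives a subvariety $\Delta$ disjoint from $U_\beta$ with $\operatorname{wt}x_\Delta\ge-\dim\Delta$. This contradicts Step 2. Thus $\mathsf F_\beta=[\mathcal A_\beta]$.

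The two sides of part 1 now have the same class. Both are pure of weight zero, by Corollary 3.3 and because the addition maps are finite. So they are isomorphic.

Setting $t=1$ in $\mathsf W=\mathsf W^{\rm GV}$ gives $\Omega=\mathbb L^{-(\beta^2+1)/2}\sum_j[\mathcal I_{\beta,j}]$. Since $h$ is proper, $h_*\mathrm{IC}$ is pure of weight zero. This proves part 2. ∎

## 8. Proof of Theorem B

We apply the preceding results to projective completions of total spaces of line bundles on $C$, keeping only divisors disjoint from infinity. These divisors form the Hitchin bases. Pure sheaves supported on them are Higgs bundles.

For the zero section $C$, formulas (5) and (8) give
$$\sum_r\mathsf Z|_{rC}\,Q^r=\sum_\lambda Q^{|\lambda|}\prod_{\square\in\lambda}\mathbb L^{-(2a+1)C^2/2}\;t^{-((2a+1)C^2+(2l+1)K\cdot C)/2}\;\zeta_C(\mathbb L^at^{a+l+1}).\tag{10}$$
Here we used $\sum_j\lambda_j^2=\sum_\square(2a+1)$ and $\sum_j(2j+1)\lambda_j=\sum_\square(2l+1)$. Formula (10) does not require negativity.

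We will take weight polynomials in a variable $u$, so that
$$s\mapsto u,\qquad\zeta_C(t)\mapsto\frac{(1-ut)^{2g}}{(1-t)(1-u^2t)}.$$
The group $H^i(M_r)$ is pure of weight $i$, since $M_r$ is smooth and retracts onto its proper nilpotent cone.

### 8.1 The case $\deg L>2g-2$

On $\operatorname{Tot}(L)$ we have $C^2=\deg L$ and $K\cdot C=-k$, and all compact curves are negative. Let $\beta=r[C]$. Scaling contracts the Hitchin base to the point $rC$. By Theorem A(2), the stalk of $\mathcal I_{\beta,j}$ at that point is $\bigoplus_i\operatorname{gr}^P_jH^i(M_r)[-i]$.

By Theorem A(1), the coefficient of $Q^r$ in $\operatorname{Log}$ of (10) has weight polynomial
$$\frac{(-u)^{-r^2\deg L}\,t^{1-g_\beta}}{(1-t)(1-u^2t)}\sum_{i,j}\dim\operatorname{gr}^P_jH^i(M_r)\,(-u)^it^j.$$
Substitute $t=w^2$ and $u=1/(zw)$. Then (10) becomes the series defining $\mathbb H_r$. Since $2g_\beta-2=r^2\deg L-kr$, we obtain the theorem in this case.

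### 8.2 The case $L=K_C$

Passing from twisted to ordinary Higgs bundles by vanishing cycles is an idea of Maulik–Shen [MS2].

Fix a point $o\in C$. Let $\mathsf Z^1$ and $\mathsf Z^0$ be the chain series of $\operatorname{Tot}(K_C(o))$ and of $C\times\mathbb A^1$. On their Hitchin bases define
$$f_1=\operatorname{tr}\big((\operatorname{res}_o\theta)^2\big),\qquad f_0=-\operatorname{tr}(\theta^2).$$
Both functions are additive under addition of divisors.

We use exponential and monodromic mixed Hodge structures ([KS, §§4, 7.4], [DM, §2]), through the following facts.

- The Grothendieck ring $\mathcal E$ of exponential structures is $K_0(\mathrm{MHM}(\mathbb A^1))$ modulo constant objects. It is a $\lambda$-ring under additive convolution.
- A variety with a function has class $[Y,f]=[f_!\mathbb Q]$. A nonzero linear function on a vector space has class zero, also in families.
- Objects smooth outside $0$ give the monodromic structures, and are identified with their vanishing cycles at $0$. The weight polynomial is a $\lambda$-ring homomorphism on their classes.
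- One can take $\mathbb L^{1/2}=[\mathbb A^1,x^2]$, compatibly with our $\lambda$-ring conventions. Its weight polynomial is $-u$.

Direct image with compact support along $f_1$ or $f_0$ is thus a $\lambda$-ring homomorphism. We denote it by $\int$ and record the rank by $Q$.

**Lemma 8.1.** $\int\mathsf Z^1=\int\mathsf Z^0$.

*Proof.* On both surfaces, apply Proposition 4.1 to the Higgs bundles whose underlying bundle $E$ has $\mu_{\min}(E)\ge-c$. For $c\gg0$ this class contains all terms of chains of bounded rank, since those terms are generically generated by a fixed finite list of line bundles.

The numbers $h^0$ and $\chi$ depend only on $E$. So it suffices to prove, for families of bundles $E$ of rank $r$, that
$$\mathbb L^{-(2g-1)r^2/2}\,[V,f_1]=[\operatorname{End}E,f_0],\qquad V=\operatorname{Hom}(E,E\otimes K_C(o)).\tag{11}$$
Stratify the family so that all vector spaces below form trivial bundles.

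Let $A\subset\operatorname{End}(E_o)$ be the image of $\operatorname{End}E$. By Serre duality, $\operatorname{res}_o(V)$ is the orthogonal of $A$ under the trace form. On $V\times\operatorname{End}(E_o)$, consider the function
$$2\operatorname{tr}(\operatorname{res}_o\theta\cdot\xi)-\operatorname{tr}(\xi^2)=f_1(\theta)-\operatorname{tr}\big((\xi-\operatorname{res}_o\theta)^2\big).$$
The right side shows that its class is $\mathbb L^{r^2/2}[V,f_1]$.

The left side is affine linear in $\theta$, so only $\xi\in A$ contributes. Its class is therefore
$$\mathbb L^{\dim V}[A,-\operatorname{tr}\xi^2]=\mathbb L^{\dim V-\hom(E,E(-o))}[\operatorname{End}E,f_0].$$
The exponent is $\chi(\mathcal End\,E\otimes K_C(o))=gr^2$. This proves (11). ∎

Let $\sum_r\mathsf f_rQ^r$ be $\operatorname{Log}$ of the series (10) for $C\times\mathbb A^1$, where $C^2=0$ and $K\cdot C=2g-2$. A chain on $C\times\mathbb A^1$ splits uniquely according to the points of $\mathbb A^1$. By the relative form of (1), the rank $r$ part of $\operatorname{Log}\mathsf Z^0$ is the constant class $\mathsf f_r$ on the small diagonal of $\operatorname{Sym}^r\mathbb A^1$. On that diagonal $f_0=-rx^2$. Hence
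$$\int\operatorname{Log}\mathsf Z^0=\mathbb L^{1/2}\sum_r\mathsf f_rQ^r.\tag{12}$$

Let $M'$ be the moduli space for the line bundle $K_C(o)$, with the same rank and degree as $M_r$, and let $h$ be its Hitchin map. Let $\mathcal P'_n$ be the perverse cohomology objects of $h_*\mathbb Q\otimes\mathbb L^{-\dim M'/2}$. Define $\mathcal P_n$ in the same way for $M_r$. By Theorem A, the rank $r$ part of $\operatorname{Log}\mathsf Z^1$ is
$$\frac{\mathbb L^{1/2}\,t}{(1-t)(1-\mathbb Lt)}\sum_n(-t)^n[\mathcal P'_n].\tag{13}$$

**Lemma 8.2.** $\int[\mathcal P'_n]=[H^*_c(\mathcal P_n)]$.

*Proof.* Frame $E$ at $o$, and consider the residue map from the framed moduli space to $\mathfrak{gl}_r$. The cokernel of its differential injects into the second hypercohomology of
$$\mathcal End\,E(-o)\xrightarrow{[\theta,\,\cdot\,]}\mathcal End\,E\otimes K_C.$$
This space is dual to $\operatorname{End}(E,\theta)=\mathbb C$. Residues are traceless, so the residue map is a submersion to $\mathfrak{sl}_r$.

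Thus $f_1\circ h$ is a Morse–Bott function with critical locus $\{\operatorname{res}_o\theta=0\}=M_r$. Its normal quadratic bundle has the connected structure group $\mathrm{PGL}_r$. Its vanishing cycles are therefore $\mathbb Q_{M_r}\otimes\mathbb L^{(r^2-1)/2}$. Vanishing cycles are perverse exact and commute with proper direct image, so $\phi_{f_1}\mathcal P'_n=\mathcal P_n$.

The object $\mathcal P'_n$ is equivariant for the contracting action on the Hitchin base, and $f_1$ is homogeneous of positive weight. So $f_{1!}\mathcal P'_n$ is smooth outside $0$, and the natural map
$$H^*_c(\phi_{f_1}\mathcal P'_n)\to\phi_{\rm id}\,f_{1!}\mathcal P'_n$$
is an isomorphism. To see the latter, take Verdier duals. One side becomes the global cohomology of the vanishing cycles. The other becomes the cohomology of the base relative to a nonzero fibre of $f_1$. By contraction, both restrict isomorphically to the stalk of the vanishing cycles at the origin. ∎

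Combining (12), (13) and the two lemmas gives
$$t^{-1}(1-t)(1-\mathbb Lt)\,\mathsf f_r=\sum_nt^n\,[H^*_c(\mathcal P_n[-n])].$$

Put $\dim M_r=2N=r^2(2g-2)+2$. The complex $H^*_c(\mathcal P_n[-n])$ is dual to
$$H^*(\mathcal P_{-n}[n])=\bigoplus_i\operatorname{gr}^P_{N-n}H^i(M_r)[-i]\otimes\mathbb L^{-N}.$$
So $t^{-1}(1-t)(1-\mathbb Lt)\mathsf f_r$ has weight polynomial
$$(u^2t)^N\sum_{i,j}\dim\operatorname{gr}^P_jH^i(M_r)\,(-u)^{-i}t^{-j}.$$

Substitute $t=w^{-2}$ and $u=zw$. The series (10) for $C\times\mathbb A^1$ becomes the series defining $\mathbb H_r$ with $k=0$. The factor $t^{-1}(1-t)(1-u^2t)$ becomes $(z^2-1)(1-w^2)$. Therefore
$$\mathbb H_r(z,w)=z^{2N}\sum_{i,j}\dim\operatorname{gr}^P_jH^i(M_r)\,(-zw)^{-i}w^{2j}.\qquad∎$$
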